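\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\begin{document}

\begin{center}
\LARGE\textbf{Ranks of abelian varieties in wild abelian towers}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip10mm
\noindent\textbf{Contents}
\begin{enumerate}
\item[] Introduction
\item[1.] Frobenius and the operator $\psi$
\item[2.] The case of small conductor
\item[3.] The case of large conductor
\item[4.] The global case
\item[5.] The case of abelian varieties
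\end{enumerate}

\noindent\textbf{Résumé}

Soit $A$ une variété abélienne sur un corps global de caractéristique $p$. Nous majorons son rang sur les extensions abéliennes non ramifiées hors d'un ensemble fini fixé, en fonction des seules parties premières à $p$ des conducteurs de Swan. Il en résulte que le rang est en $O(p^n)$ dans toute $\Z_p$-extension dont les sauts de ramification finissent par croître de façon minimale, sans hypothèse sur $A$ ni sur sa réduction.

\noindent\textbf{Abstract}

Let $A$ be an abelian variety over a global field of characteristic $p$. We bound its rank over the abelian extensions unramified outside a fixed finite set, in terms of the prime-to-$p$ parts of the Swan conductors alone. It follows that the rank is $O(p^n)$ in every $\Z_p$-extension whose ramification breaks eventually grow at the minimal rate, with no hypothesis on $A$ or on its reduction.

Key words: overconvergent $F$-isocrystals, rigid cohomology, Swan conductor, Artin--Schreier--Witt towers, Mordell--Weil rank, Selmer groups.

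\section*{Introduction}

This article concerns the growth of Mordell--Weil ranks in wildly ramified towers of function fields. Over a number field, the rank of an abelian variety over the $n$-th layer of a $\Z_p$-extension is $O(p^n)$, whatever the reduction at $p$. This comes from the finite generation of the dual Selmer group, the starting point of Mazur's theory [Ma]. In characteristic $p$ that finite generation is known when the ramified places are of good ordinary or split multiplicative reduction [Ta 1] (see also [O-T], [B-L]), and it can fail at a supersingular place [Ta 2]. The general bounds depend on the genus, which in a ramified tower is at least of order $p^{2n}$, and the explicit formula improves them only by a logarithm [Br]. The problem is to recover $O(p^n)$ without ordinarity.

Let $K$ be the function field of a smooth projective connected curve $X$ over a finite field of characteristic $p$, and let $S$ be a non-empty finite set of places. For a Galois character $\chi$ of finite order, unramified outside $S$, let $n_v(\chi)$ be its Swan conductor at $v$. Let $d_v(\chi)$ be the \emph{prime-to-$p$ part} of $n_v(\chi)$, or $0$ if $n_v(\chi)=0$, and put $d(\chi)=\sum_v d_v(\chi)$.

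For every abelian variety $A$ over $K$ we find a constant $C=C(A,S)$ such that
$$
\rank A(L)\ \leqslant\ \corank_{\Z_p}\Sel_{p^\infty}(A/L)\ \leqslant\ C\sum_{\chi}\bigl(1+d(\chi)\bigr)
$$
for all finite abelian extensions $L/K$ unramified outside $S$, where $\chi$ runs over the characters of $\Gal(L/K)$ [theorem (5.1)]. The Grothendieck--Ogg--Shafarevich formula gives such a bound with $n_v$ in place of $d_v$: we show that the power of $p$ in the conductor does not count.

This gives $O(p^n)$, for every $A$, in the $\Z_p$-extensions whose upper breaks eventually satisfy $u_{n+1}=pu_n$, among them the towers of Davis, Wan and Xiao [D-W-X]. If $A$ is ordinary over $K$, with arbitrary reduction, no condition on the breaks is needed [corollary (5.2)]. The order $p^n$ is attained, and the dependence on $d(\chi)$ is optimal up to a logarithm (5.3). For non-ordinary $A$ and towers with $d(\chi)$ unbounded, we do not decide whether the rank is $O(p^n)$.

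The theorem follows from a bound on the Frobenius eigenspaces in the cohomology of $M\otimes\chi$, for an arbitrary overconvergent $F$-isocrystal $M$ [theorem (4.1)]. In \S1 we pass to eigenvectors of Dwork's operator $\psi$. The slope filtration of $M$ exists only in the convergent category, but it can be approximated by an overconvergent basis, and this is enough.

We then bound the poles of an eigenvector reduced modulo the maximal ideal. Where the conductor is small, convexity suffices (\S2). Where it is large, we work on the circle of convergence of the Artin--Hasse series attached to $\chi$. There an eigenvector with a high pole must have a non-zero coefficient in an explicit range of $O(d_v(\chi))$ exponents (\S3). Setting these coefficients to zero leaves a space of bounded dimension (\S4). In \S5 the results of Kato and Trihan [K-T] carry the bound over to Selmer groups.

\section*{1. Frobenius and the operator $\psi$}

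We regard $X$ as a curve over $\F_p$, and Frobenius means the $p$-th power. We normalize $\ord(p)=1$ and $|p|=p^{-1}$. The coefficient field $E$ is a finite extension of $\Q_p$, with ring of integers $O$, maximal ideal $\m$ and residue field $\kappa$. All operators are $E$-linear. We enlarge $E$ freely: this changes no dimension and none of the constants below.

\textbf{1.1.} Let $U\subset X\setminus S$ be a non-empty open set. Choose $x\in K$ with a simple pole at each place of $S$. It is not a $p$-th power, so after shrinking $U$ it defines an étale map $U\to\mathbb{G}_m$. Let $R$ be the weak completion of an étale $\Z_p[x,x^{-1}]$-algebra lifting $\cO(U)$, and let $\varphi$ be the lift of Frobenius with $\varphi(x)=x^p$. Then $R$ is free over $\varphi(R)$ on $1,x,\dots,x^{p-1}$, its radical contains $p$, and its completion $\hat R$ is faithfully flat over it [vdP]. Put $R_O=R\otimes_{\Z_p}O$ and $R_E=R_O[1/p]$.

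An overconvergent $F$-isocrystal on $U$ with coefficients in $E$ gives a finite projective $R_E$-module $M$. It carries a derivation $\nabla$ over $x\,d/dx$ and a semilinear map $\varphi$ inducing $\varphi^*M\simeq M$, with $\nabla\varphi=p\varphi\nabla$. The rigid cohomology $H^1(U,M)=M/\nabla M$ has finite dimension [Ked 1], and its Frobenius is $F=p\varphi$.

Each $m\in M$ is uniquely a sum $\sum_{i=0}^{p-1}x^i\varphi(m_i)$, and we put $\psi(m)=m_0$. Then $\psi\varphi=1$ and $\psi\nabla=p\nabla\psi$.

\noindent\textbf{Lemma (1.1.1)}. \textit{For $\alpha\in E^\times$ and $\lambda=p/\alpha$ one has}
$$\dim H^1(U,M)^{F=\alpha}\leqslant\dim M^{\psi=\lambda}<\infty .$$

\noindent\textit{Proof}. Since $\psi(\varphi(a)m)=a\psi(m)$, the map $\lambda^{-1}\psi$ is a Dwork operator, hence nuclear ([Mo, \S2], [vdP, \S5]). Thus $M$ is the direct sum of a finite-dimensional subspace on which $\psi-\lambda$ is nilpotent and a subspace on which it is bijective. So the kernel and cokernel of $\psi-\lambda$ on $M$ have the same finite dimension.

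On $H^1(U,M)$ we have $\psi=pF^{-1}$. The left side is therefore the dimension of the cokernel of $\psi-\lambda$ on $H^1(U,M)$, which is a quotient of the cokernel on $M$. $\square$

\textbf{1.2.} If $\varphi$ has matrix $\Phi$ in a basis of $M$, then $\psi$ acts on columns of coordinates by $g\mapsto\psi(\Phi^{-1}g)$. Let $r$ be the rank of $M$.

\noindent\textbf{Lemma (1.2.1)}. \textit{After shrinking $U$ and enlarging $E$, there is a basis of $M$ in which $\Phi^{-1}=\Delta B$, where}
\begin{itemize}
\item[(i)] \textit{$\Delta=\mathrm{diag}(\mu_1,\dots,\mu_r)$ with $\mu_i\in E^\times$, and the $-\ord\mu_i$ are the generic slopes of $M$;}
\item[(ii)] \textit{$B\in\GL_r(R_O)$, and its reduction $\overline B$ satisfies $\overline B_{ij}=0$ whenever $\mu_i\neq\mu_j$.}
\end{itemize}

\noindent\textit{Proof}. Shrink $U$ so that the slopes are constant. The convergent $F$-isocrystal $\hat M=M\otimes_R\hat R$ then has a filtration with isoclinic quotients ([Ka 2], [Ked 3, \S4]). Once $E$ contains the necessary roots of $p$, the quotient of slope $s$, equipped with $p^{-s}\varphi$, is unit-root. It therefore contains a lattice on which $p^{-s}\varphi$ induces an isomorphism [Cr 1]. Shrinking $U$, we may take these lattices to be free.

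Lift their bases to a basis of $\hat M$, so that $\Phi$ is block triangular. Multiplying the successive blocks of the basis by rapidly increasing powers of $p$ makes the off-diagonal blocks as small as we wish. This gives (i) and (ii) over $\hat R$.

Both properties persist under a small change of basis, and $M$ is dense in $\hat M$. So the basis can be chosen in $M$. By faithful flatness it is a basis of $M$, and $B\in\GL_r(R_O)$. $\square$

We fix such a basis until the end of \S3.

\textbf{1.3.} For $w\in X\setminus U$, with residue field $k_w$, let $\cO_w^\dagger$ be the ring of series $\sum_{j\in\Z}a_jz^j$ with $a_j\in W(k_w)$ and $|a_j|\rho^j$ bounded for some $\rho>1$. Here $z$ lifts the inverse of a uniformizer, so that $\cO_w^\dagger/p=K_w$. The ring $R$ embeds in $\cO_w^\dagger$ and $\varphi$ extends to it [Cr 2]. The formula of 1.1 then extends $\psi$. For $w\in S$ we take $z=x$.

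For $E$ large, an element of $\cO_w^\dagger\otimes_{\Z_p}E$ is a family of Laurent series over $E$, indexed by the embeddings $k_w\to\kappa$. We call these its components. For any non-zero finite family $g$ of such series $g_i=\sum_j a_{ij}z^j$, put
$$
|g|_\rho=\sup_{i,j}|a_{ij}|\rho^j,\qquad \deg g=\max\{j:\ |a_{ij}|=|g|_1\text{ for some }i\}.
$$
If $|g|_1=1$, then $\deg g$ is the order of the pole at $w$ of $g \bmod \m$. For $\rho>1$, the terms with $j<\deg g$ are strictly smaller than the largest term with $j=\deg g$. Hence
$$
|g|_{\rho^p}\geqslant\rho^{(p-1)\deg g}\,|g|_\rho. \leqno{(1.3.1)}
$$

\textbf{1.4.} Let $U'\to U$ be a finite étale Galois cover with abelian group $G$. It lifts to a Galois $R$-algebra $R'$ with a Frobenius commuting with $G$. This makes $R'[1/p]$ an overconvergent $F$-isocrystal on $U$, and $H^1(U',M)=H^1(U,M\otimes_R R')$ compatibly with Frobenius [Et 2, (4.1), (4.2.3.4), (4.3)].

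For a character $\chi:G\to O^\times$, let $\Lambda_\chi\subset R'\otimes O$ be the submodule on which $G$ acts by $\chi$. By Galois descent it is an invertible $R_O$-module, and its formation commutes with reduction modulo $\m$. Putting $M(\chi)=M\otimes\Lambda_\chi$, we have
$$
H^1(U',M)=\bigoplus_\chi H^1(U,M(\chi)). \leqno{(1.4.1)}
$$

Until the end of \S3, $\chi$ has $p$-power order and is unramified outside $S$. Then $\chi\equiv1 \bmod \m$, so $\Lambda_\chi/\m=\cO(U)\otimes\kappa$. Thus $\Lambda_\chi$ has a generator $\varepsilon$ reducing to $1$.

\noindent\textbf{Lemma (1.4.2)}. \textit{Let $w\in X\setminus U$, $n=n_w(\chi)$ and $d=d_w(\chi)$. For $E$ large, $\Lambda_\chi\otimes_R\cO_w^\dagger$ has a generator $\varepsilon_w\equiv\varepsilon \bmod \m$ with $\varphi(\varepsilon_w)=(u\Theta)^{-1}\varepsilon_w$, where $u$ is a root of unity and $\Theta$ is as follows.}
\begin{itemize}
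\item[(i)] \textit{If $n=0$, then $\Theta=1$.}
\item[(ii)] \textit{If $n>0$, put $\rho_n=p^{1/((p-1)n)}$ and $y=\varpi x$, with $\varpi\in E$ and $|\varpi|=\rho_n^{-1}$. Each component of $\Theta$ lies in $1+yO[[y]]$. Its reduction $\tilde\Theta$ lies in $\kappa[[y^d]]$ and satisfies, for some $c\in\kappa^\times$,}
\end{itemize}
$$
y\frac{d\tilde\Theta}{d y}=d\Bigl(\sum_{i\geqslant0}(cy^d)^{p^i}\Bigr)\tilde\Theta . \leqno{(1.4.3)}
$$

\noindent\textit{Proof}. We first work over the $p$-adic completion of $\cO_w^\dagger$, where unit-root $\varphi$-modules correspond to Galois representations of $K_w$ [Ka 1, 4.1.1]. An unramified character of $p$-power order corresponds to a multiplier $u\in\mu_{p^\infty}$.

Suppose $n>0$, so that $w\in S$. Let $m$ run over the positive integers prime to $p$, and $\beta$ over an $\F_p$-basis of $k_w$. Let $t_{m\beta}$ be the $\Z_p$-valued character attached to the Witt vector $[\beta x^m]$. By Artin--Schreier--Witt theory and the conductor formula [K-W, \S3], our character is an unramified character times a finite product $\prod\zeta_{m\beta}^{\,t_{m\beta}}$. Here $\zeta_{m\beta}$ is a root of unity of order $p^{1+f(m,\beta)}$ with $f(m,\beta)\geqslant0$, and
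$$n=\max\, mp^{f(m,\beta)}.$$

Let $\mathrm{AH}(T)=\exp(\sum_i T^{p^i}/p^i)\in\Z_p[[T]]$, and define $\pi_{m\beta}\in\m$ by $\mathrm{AH}(\pi_{m\beta})=\zeta_{m\beta}$. For a Teichmüller element $a$ of an unramified extension of $\Q_p$, the product of the conjugates of $\mathrm{AH}(Ta)$ is $\mathrm{AH}(T)^{\mathrm{Tr}\,a}$. So on the affine line the character $\zeta_{m\beta}^{\,t_{m\beta}}$ has multiplier $\mathrm{AH}(\pi_{m\beta}[\beta]x^m)$. Inverting all the $\zeta_{m\beta}$ if necessary, we may take
$$\Theta=\prod_{m,\beta}\mathrm{AH}(\pi_{m\beta}[\beta]x^m).$$

We have $|\pi_{m\beta}|\rho_n^m\leqslant1$, with equality exactly when $mp^{f(m,\beta)}=n$. Equality forces $m=d$. So, in the component indexed by $\tau$, we get $\tilde\Theta=\prod_\beta\mathrm{AH}(c_\beta y^d)$, where $\beta$ runs over a non-empty set on which the $\zeta_{d\beta}$ all have the same order. The ratios of the corresponding $\pi_{d\beta}$ reduce into $\F_p^\times$. Hence $c_\beta=c_0a_\beta\tau(\beta)$ with $c_0\neq0$ and $a_\beta\in\F_p^\times$. The $\beta$ are independent, so $c=\sum c_\beta\neq0$. Logarithmic differentiation gives (1.4.3).

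It remains to descend from the completion. We have found $\varepsilon_w=b\varepsilon$, where the unit $b$ satisfies $\varphi(b)=ab$ with $a\in\cO_w^\dagger\otimes O$ and $a\equiv1\bmod\m$. A vector $b$ over the completion satisfying $\varphi(b)=ab$, with $a$ a matrix over $\cO_w^\dagger$, is overconvergent [Ked 2, 1.2.7]. Finally $b\bmod\m$ is fixed by Frobenius, so it lies in $\kappa^\times$, and we rescale it to $1$. $\square$

For $\lambda\in E^\times$ put $V(\chi,\lambda)=M(\chi)^{\psi=\lambda}$. In the basis given by (1.2.1) and $\varepsilon_w$, its elements satisfy
$$
\lambda g=\psi(u\,\Theta\,\Delta B\,g). \leqno{(1.4.4)}
$$
We write $\deg_w g$ for the degree of this column. The degree is the same if $\varepsilon$ is used in place of $\varepsilon_w$.

\section*{2. The case of small conductor}

\noindent\textbf{Theorem (2.1)}. \textit{Let $w\in X\setminus U$, $n_0\geqslant1$ and $\delta>0$. There is an integer $N$ such that $\deg_w g\leqslant N$ for all non-zero $g\in V(\chi,\lambda)$, whenever $n_w(\chi)\leqslant n_0$ and $|\lambda|\geqslant\delta$.}

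\noindent\textit{Proof}. For $\rho>1$ close to $1$ we have $|\varphi(z)-z^p|_\rho<\rho^p$. On a closed annulus made of such radii, consider the map
$$(h_0,\dots,h_{p-1})\longmapsto h=\sum z^i\varphi(h_i).$$
For the lift $z\mapsto z^p$ it would be bijective, with $|h|_\rho=\max\rho^i|h_i|_{\rho^p}$. The actual map differs from that one by an operator of norm $<1$, so it has the same two properties. Since $\psi(h)=\sum\psi(z^i)h_i$, we get $|\psi(h)|_{\rho^p}\leqslant C_1|h|_\rho$ for a constant $C_1$.

By (1.4.2), $|\Theta|_\rho\leqslant1$ for $1\leqslant\rho\leqslant\rho_{n_0}$. So (1.4.4) gives constants $\rho_*>1$ and $C_2$, independent of $\chi$, $\lambda$ and $g$, with
$$|g|_{\rho^p}\leqslant C_2|g|_\rho\qquad(1<\rho\leqslant\rho_*).$$
The right side is finite for $\rho$ close to $1$. By iteration it is finite for $\rho=\rho_*$. Now (1.3.1) gives $\rho_*^{(p-1)\deg_wg}\leqslant C_2$. $\square$

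\section*{3. The case of large conductor}

\noindent\textbf{Theorem (3.1)}. \textit{Let $v\in S$. There are integers $n_0$, $N$ and $C$ with the following properties, for all $\chi$ with $n_v(\chi)>n_0$ and all $\lambda\in E^\times$.}
\begin{itemize}
\item[(1)] \textit{The space $V(\chi,\lambda)$ has a subspace of codimension at most $C\,d_v(\chi)$ whose non-zero elements satisfy $\deg_vg\leqslant N$.}
\item[(2)] \textit{If $\ord(\lambda/\mu_i)\in\Z$ for all $i$, this subspace can be taken of codimension at most $C$.}
\end{itemize}

\noindent\textit{Proof}. Write $\psi_0(\sum a_jT^j)=\sum a_{pj}T^j$, for series in any one variable $T$. We need two lemmas.

\noindent\textbf{Lemma (3.1.1)}. \textit{Let $d$ be prime to $p$, and let $\tilde\Theta\in1+y^d\kappa[[y^d]]$ satisfy (1.4.3) with $c\neq0$. Let $b\geqslant1$ be an integer. If $h\in\kappa[y]$ is non-zero of degree $<bd$, then $\psi_0(\tilde\Theta h)$ has a non-zero coefficient of degree $<bd$.}

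\noindent\textit{Proof of lemma (3.1.1)}. Put $\theta=y\,d/dy$ and
$$\mathcal T(h)=\psi_0(\tilde\Theta h),\qquad \mathcal D(h)=\theta h+dcy^dh .$$
By (1.4.3),
$$
\theta(\tilde\Theta h)=\tilde\Theta\,\mathcal D(h)+\ell(y^p)\,\tilde\Theta h,\qquad\text{where }\ \ell(y)=d\sum_{i\geqslant1}c^{p^i}y^{dp^{i-1}} .
$$
As $\psi_0\theta=0$ in characteristic $p$, it follows that $\mathcal T(\mathcal Dh)=-\ell\,\mathcal T(h)$. The operator $\mathcal D$ raises degrees by exactly $d$, and $\ell$ vanishes to order exactly $d$ at $y=0$.

For $0\leqslant i<d$, let $k\in[0,p-1]$ be the integer with $p\mid i+kd$, and put $i'=(i+kd)/p$. Then $0\leqslant i'<d$ and $pi'\equiv i\bmod d$, so $i\mapsto i'$ is a permutation. By (1.4.3), the coefficient of $y^{kd}$ in $\tilde\Theta$ is $c^k/k!\neq0$. Hence $\mathcal T(y^i)$ has order $i'$.

The polynomials $\mathcal D^ay^i$, for $0\leqslant a<b$ and $0\leqslant i<d$, form a basis of the polynomials of degree $<bd$. Their images under $\mathcal T$ have the orders $ad+i'$, which are distinct and $<bd$. $\square$

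\noindent\textbf{Lemma (3.1.2)}. \textit{After a finite extension of $k_v$ and of $E$, there is a matrix $P\in\GL_r(\cO_v^\dagger\otimes O)$ commuting with $\Delta$ such that}
$$\varphi(P)^{-1}BP=D(1+Y).$$
\textit{Here $D$ is diagonal, the components of its diagonal entries are powers of $x$ times units of $O$, and $|Y|_\rho<1$ for all $\rho>1$ close to $1$.}

\noindent\textit{Proof of lemma (3.1.2)}. Each diagonal block of $\overline B^{-1}$ is the Frobenius matrix of a unit-root $\varphi$-module over $K_v\otimes\kappa$. It corresponds to a Galois representation over $\kappa$ [Ka 1, 4.1.1]. After extending $k_v$, the image of this representation is the image of inertia. It has a normal $p$-subgroup with cyclic quotient, so it is triangularizable once $\kappa$ is large. We may thus assume that $\overline B$ is upper triangular.

Now change the basis by $\mathrm{diag}(x^{-k},x^{-2k},\dots,x^{-rk})$. This multiplies $\overline B_{ij}/\overline B_{ii}$ by $x^{-k(j-i)}$. For $k$ large, $\overline B$ becomes $\overline D(1+\overline Y)$, where $\overline D$ is diagonal with monomial components and $\overline Y$ involves only negative powers of $x$.

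Lift the total change of basis block by block to $P$, lift $\overline D$ to $D$, and define $Y$ by the equation of the lemma. The part of $Y$ with negative exponents has norm at most $\rho^{-1}$. The other part has norm $<1$ for $\rho=1$, and hence for $\rho$ close to $1$. $\square$

We return to the theorem. The data $P$, $D$, $Y$ do not depend on $\chi$ or $\lambda$. Choose $n_0$ such that $|Y|_\rho<1$ for $1<\rho\leqslant\rho_{n_0}$. Let $n=n_v(\chi)>n_0$, and put $d=d_v(\chi)$ and $\rho=\rho_n$, so that $\rho^{p-1}=p^{1/n}$.

We replace the column $g$ by $P^{-1}g$, which changes degrees by a bounded amount. Let $g_i$, for $i\in I$, be the components of its entries. Since $\varphi(x)=x^p$, equation (1.4.4) becomes
$$
\lambda\,g_{i^+}=\nu_i\,\psi_0\bigl(x^{e_i}\,\Theta_i\,(g+Yg)_i\bigr)\qquad(i\in I). \leqno{(3.1.3)}
$$
Here $i\mapsto i^+$ is a permutation of $I$, which only permutes the components of each entry, and $\Theta_i$ is a component of $\Theta$. The constant $\nu_i$ is a unit times the corresponding entry of $\Delta$, so $|\nu_{i^+}|=|\nu_i|$. The set $I$ and the integers $e_i$ are independent of $\chi$ and $\lambda$. Put
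$$
e=\max|e_i|,\qquad j_i=n\ord(\lambda/\nu_i),\qquad\text{so that }\ \rho^{(p-1)j_i}=|\nu_i/\lambda| .
$$
Define the intervals
$$
J_i=[\,j_i-e,\ j_i+2e+d\,]\ \text{ in case (1)},\qquad J_i=[\,j_i-e,\ j_i+e\,]\ \text{ in case (2)} .
$$
Note that $J_{i^+}=J_i$.

Let $V'\subset V(\chi,\lambda)$ be the subspace on which, for every $i$ and every integer $j\in J_i$, the coefficient of $x^j$ in $g_i$ is zero. Its codimension is at most $|I|(3e+d+1)$ in case (1) and $|I|(2e+1)$ in case (2). It suffices to show that $\deg g<e$ for all non-zero $g\in V'$. Suppose on the contrary that $\deg g\geqslant e$.

\textit{Reduction on the circle of radius $\rho$.} If $1<t\leqslant\rho$ and $|g|_t$ is finite, then $|g|_{t^p}$ is finite by (3.1.3). By iteration $|g|_{\rho^p}$ is finite. So, in the variable $y=\varpi x$ of (1.4.2), the coefficients of $g$ tend to $0$ in both directions.

Scale $g$ so that $|g|_\rho=1$. Then each $g_i$ has coefficients in $O$ as a series in $y$, and it reduces to a Laurent polynomial $\tilde g_i\in\kappa[y,y^{-1}]$. By 1.3, the exponents occurring in the $\tilde g_i$ are at least $\deg g$, hence at least $e$. Choose $i$ with $\tilde g_i\neq0$, and let $j$ be the degree of $\tilde g_i$.

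\textit{An upper bound for $j$.} The term in $x^j$ gives $|g_i|_{\rho^p}\geqslant\rho^{(p-1)j}$. On the other hand $|\psi_0(h)|_{\rho^p}\leqslant|h|_\rho$ for all $h$. So the equation (3.1.3) with left side $\lambda g_i$ gives $|g_i|_{\rho^p}\leqslant|\nu_i/\lambda|\rho^e$. Therefore
$$
j\leqslant j_i+e. \leqno{(3.1.4)}
$$

\textit{A non-zero coefficient of $g_{i^+}$.} The series $h=y^{e_i}\Theta_i(g+Yg)_i$ has coefficients in $O$ in the variable $y$. Since $|Y|_\rho<1$, it reduces to $\tilde\Theta_i\,y^{e_i}\tilde g_i$. The factor $y^{e_i}\tilde g_i$ is a non-zero \emph{polynomial} of degree $j+e_i$. Let $bd$ be the least multiple of $d$ greater than $j+e_i$. By (3.1.1) there is an integer $m<bd$ such that the coefficient of $y^{pm}$ in $h$ is a unit.

By (3.1.3), the coefficient of $x^m$ in $g_{i^+}$ then has absolute value
$$|\nu_i/\lambda|\,\rho^{\,e_i-pm}.$$
In particular it is not zero, so $m\notin J_i$. This absolute value is at most $\rho^{-m}$, because $|g|_\rho=1$. Hence $(p-1)m\geqslant(p-1)j_i+e_i$, and
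$$
j_i-e\leqslant m<bd. \leqno{(3.1.5)}
$$

\textit{For (1).} By (3.1.4), $bd\leqslant j+e_i+d\leqslant j_i+2e+d$. So (3.1.5) gives $m\in J_i$, a contradiction.

\textit{For (2).} Here $j_i$ is a multiple of $n$, hence of $d$. The coefficient of $x^j$ in $g_i$ is not zero, so $j\notin J_i$, and (3.1.4) forces $j<j_i-e$. Thus $j+e_i<j_i$ and $bd\leqslant j_i$. Again (3.1.5) gives $m\in J_i$, a contradiction. $\square$

\noindent\textbf{Remark (3.2)}. Lemma (3.1.1) is a form of the fact that, on the affine line, the Newton polygon meets its lower bound at the multiples of $d$ ([D-W-X], [K-Z]). The proof given here is direct, and uses Dwork's twisted derivation modulo $p$. The use of annuli whose width is fixed by the Swan conductor, to separate local from global contributions, is found in the work of Kramer-Miller and Upton [KM-U].

\section*{4. The global case}

\noindent\textbf{Theorem (4.1)}. \textit{Let $M$ be an overconvergent $F$-isocrystal on a non-empty open set $U\subset X\setminus S$, and let $a>0$. There is a constant $C$ with the following properties, for every character $\chi$ of finite order unramified outside $S$ and every $\alpha\in\overline\Q_p^{\,\times}$ with $|\alpha|\leqslant a$.}
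\begin{itemize}
\item[(1)] $\dim H^1(U,M(\chi))^{F=\alpha}\leqslant C\,(1+d(\chi))$.
\item[(2)] \textit{If $\ord\alpha-s\in\Z$ for every generic slope $s$ of $M$, this dimension is at most $C$.}
\end{itemize}

\noindent\textit{Proof}. We may shrink $U$. Indeed, restriction to a smaller open set is injective on $H^1$, being dual to a surjection on $H^1_c$ [Ked 1].

By class field theory, the prime-to-$p$ part of $\chi$ is a product $\chi_0\eta$, where $\chi_0$ belongs to a fixed finite set and $\eta$ is a character of finite order of a constant field extension. Twisting by $\eta$ multiplies $F$ by a root of unity. The finitely many $M(\chi_0)$ have the same slopes as $M$. Neither twist changes the Swan conductors. We may therefore assume that $\chi$ has $p$-power order, and use the notation of \S1.

Put $\lambda=p/\alpha$, so that $|\lambda|\geqslant(pa)^{-1}$. By (1.1.1) it is enough to bound $\dim V(\chi,\lambda)$. Choose one $n_0$ for which (3.1) holds at all $v\in S$. Apply (3.1) at the places where $n_v(\chi)>n_0$, and (2.1) at the other points of $Z=X\setminus U$. We obtain an integer $N$, independent of $\chi$ and $\alpha$, and a subspace $V'\subset V(\chi,\lambda)$ whose non-zero elements satisfy $\deg_wg\leqslant N$ for all $w\in Z$. Its codimension is $O(d(\chi))$ in case (1) and $O(1)$ in case (2).

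Identify $M(\chi)$ with $R_E^r$ by means of (1.2.1) and $\varepsilon$. The lattice $R_O^r$ is the unit ball of a norm on $R_E^r$. This norm equals $|\cdot|_1$ at every $w\in Z$, since $\cO(U)\to K_w$ is injective. As $V'$ has finite dimension, $V'\cap R_O^r$ is a free $O$-module of rank $\dim V'$, and its reduction modulo $\m$ injects into $(\cO(U)\otimes\kappa)^r$. The image consists of vectors with poles of order at most $N$ along $Z$. Therefore
$$\dim V'\leqslant r\,\dim_{\F_p}H^0(X,\cO_X(NZ)),$$
which does not depend on $\chi$ or $\alpha$. $\square$

\noindent\textbf{Corollary (4.2)}. \textit{There is a constant $C=C(K,S)$ such that, for every $\chi$ as above, each zero of $L(\chi,T)$ has multiplicity at most $C(1+d(\chi))$.}

\noindent\textit{Proof}. Let $p^f$ be the order of the constant field of $K$, and let $X'$ be the smooth projective cover cut out by $\chi$. The reciprocal zeros are eigenvalues of $F^f$ on the corresponding isotypic part of $H^1(X')$. This part injects into $H^1(U,\Lambda_{\chi^{\pm1}}[1/p])$. The eigenvalues are integral, and $F^f$ is semisimple on $H^1(X')$, being the Frobenius endomorphism of an abelian variety [T]. Each of its eigenspaces is the sum of $f$ eigenspaces of $F$. Apply (4.1) to the constant isocrystal, with $a=1$. $\square$

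\noindent\textbf{Remarks (4.3)}.
\begin{itemize}
\item[(i)] The articles [D-W-X], [K-Z] and [KM-U] describe the slopes of $L(\chi,T)$ along towers, which is finer information than (4.2). These results concern constant coefficients over the projective line or an ordinary curve. In (4.1) the curve is arbitrary, and $M$ may be wildly ramified or have a jump of its Newton polygon at the points of $S$.
\item[(ii)] The study of an overconvergent object through the slope filtration of its convergent restriction goes back to Dwork and Wan [W].
\end{itemize}

\section*{5. The case of abelian varieties}

\noindent\textbf{Theorem (5.1)}. \textit{Let $A$ be an abelian variety over $K$. There is a constant $C=C(A,S)$ such that, for every finite abelian extension $L/K$ unramified outside $S$:}
\begin{itemize}
\item[(1)] $\corank_{\Z_p}\Sel_{p^\infty}(A/L)\leqslant C\sum_\chi(1+d(\chi))$, \textit{where $\chi$ runs over the characters of $\Gal(L/K)$;}
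\item[(2)] \textit{if $A$ is ordinary over $K$, this corank is at most $C\,[L:K]$.}
\end{itemize}
\textit{The same bounds hold for the rank of $A(L)$.}

\noindent\textit{Proof}. Choose $U\subset X\setminus S$ on which $A$ has good reduction, and let $U_L\to U$ be the étale cover defined by $L$. The Dieudonné isocrystal $\mathbb D$ of the dual abelian scheme is overconvergent ([Et 1], [K-T]). Its slopes lie in $[0,1]$, and its generic slopes are $0$ and $1$ when $A$ is ordinary. By Kato and Trihan [K-T, \S\S2--6],
$$
\rank A(L)\leqslant\corank_{\Z_p}\Sel_{p^\infty}(A/L)=\dim_{\Q_p}H^1_c(U_L,\mathbb D)^{F=p}.
$$
By Poincaré duality ([Cr 2], [Ked 1]), the last term is the dimension of $H^1(U_L,\mathbb D^\vee)^{F=1}$. Decompose this space by (1.4.1), and apply (4.1) with $M=\mathbb D^\vee$ and $\alpha=1$. $\square$

\noindent\textbf{Corollary (5.2)}. \textit{Let $K_\infty/K$ be a $\Z_p^m$-extension ramified at finitely many places. Let $K_n$ be the layer with group $(\Z/p^n)^m$, and let $A$ be an abelian variety over $K$. The rank of $A(K_n)$ and the corank of $\Sel_{p^\infty}(A/K_n)$ are $O(p^{mn})$ in each of the following cases.}
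\begin{itemize}
\item[(i)] \textit{$m=1$, and at each ramified place the upper breaks satisfy $u_{k+1}=pu_k$ for $k$ large.}
\item[(ii)] \textit{$K=\F_q(x)$, and $K_\infty$ is defined by Witt vectors that are finite sums $\sum_{i\geqslant0} c_i[x]^i$ with $c_i\in W(\F_q)$.}
\item[(iii)] \textit{$A$ is ordinary over $K$.}
\end{itemize}

\noindent\textit{Proof}. Case (iii) is (5.1)(2). In the other cases it suffices to show that $d(\chi)$ is bounded.

\textit{For (i)}, the non-zero Swan conductors are the breaks $u_k$, whose prime-to-$p$ parts are eventually constant.

\textit{For (ii)}, each $\chi$ comes from a $\Z_p$-linear combination of the given Witt vectors. Modulo the image of Frobenius minus $1$, every exponent $i>0$ can be replaced by its prime-to-$p$ part. The conductor formula used in (1.4.2) then bounds $d(\chi)$ by the largest exponent that occurs. $\square$

\textbf{5.3.} We give two examples over $K=\F_q(x)$, with $q=p^2$. Let $\mathcal E/\F_q$ be an elliptic curve with Frobenius $-p$, and let $\mathcal E'$ be its quadratic twist, with Frobenius $p$. By Tate's theorem [T], the rank of $\mathcal E$ over the function field of a curve is twice the multiplicity of $-p$ as a Frobenius eigenvalue of its Jacobian. The same holds for $\mathcal E'$ and $p$.

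\noindent(5.3.1) \textit{The order $p^n$ is attained.} Let $p$ be odd, and let $K_\infty$ be the $\Z_p$-extension defined by $[x]$. Let $\eta$ be the character of $K(\sqrt x)$, and let $A$ be the twist of $\mathcal E\times\mathcal E'$ by $\eta$.

If $\chi$ is a character of the tower of order $p^k>1$, then $L(\chi\eta,T)$ has odd degree $p^{k-1}$. The substitution $x\mapsto-x$ fixes $\eta$ and inverts $\chi$. By the functional equation, the reciprocal zeros are therefore stable under $\beta\mapsto q/\beta$, and one of them is $\pm p$. Hence $\rank A(K_n)\geqslant2(p^n-1)$.

\noindent(5.3.2) \textit{The term $d(\chi)$ is needed.} This example is of the type found in [T-S] and [El]. Let $l$ be an odd prime, and let $X_l$ be the curve $y^p+y=x^{p^l+1}$. It is a cyclic cover of the line of degree $p$, ramified only at infinity, and its non-trivial characters have $d(\chi)=p^l+1$.

It is a quotient of the Hermitian curve, which is maximal over $\F_{q^l}$. So its $(p-1)p^l$ Frobenius eigenvalues have the form $-p\zeta$ with $\zeta^l=1$. The primitive $\zeta$ occur equally often, and the trace is bounded because $\#X_l(\F_q)\leqslant pq+1$. Thus $-p$ has multiplicity $(p-1)p^l/l+O(1)$.

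The rank of $\mathcal E$ over these extensions of degree $p$ is therefore of order $d(\chi)/\log d(\chi)$. In particular (5.1)(2) fails without ordinarity.

\noindent\textbf{Remarks (5.4)}.
\begin{itemize}
\item[(i)] For ordinary elliptic curves, bounds like (5.2)(iii) can also be approached through the descent along Frobenius and Verschiebung studied by Ulmer [U]. In the non-ordinary case, (5.2) cannot be proved by bounding the $p$-Selmer group. For a constant supersingular elliptic curve, the dimension of that group is at least the $a$-number of the curve with function field $K_n$. In the tower of (5.3.1), this $a$-number is of order $p^{2n}$ by the lower bound of Booher and Cais [B-C].
\item[(ii)] Theorem (4.1) bounds eigenspaces and not generalized eigenspaces. So it bounds the analytic rank only when Frobenius is known to be semisimple at the central eigenvalue.
\end{itemize}

\begin{thebibliography}{D-W-X}

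\bibitem[B-L]{BL} A. Bandini, I. Longhi, \textit{Control theorems for elliptic curves over function fields}, Int. J. Number Theory 5 (2009).

\bibitem[B-C]{BC} J. Booher, B. Cais, \textit{$a$-numbers of curves in Artin--Schreier covers}, Algebra Number Theory 14 (2020).

\bibitem[Br]{Br} A. Brumer, \textit{The average rank of elliptic curves I}, Invent. Math. 109 (1992).

\bibitem[Cr 1]{Cr1} R. Crew, \textit{$F$-isocrystals and $p$-adic representations}, Proc. Sympos. Pure Math. 46, part 2 (1987).

\bibitem[Cr 2]{Cr2} R. Crew, \textit{Finiteness theorems for the cohomology of an overconvergent isocrystal on a curve}, Ann. Sci. École Norm. Sup. 31 (1998).

\bibitem[D-W-X]{DWX} C. Davis, D. Wan, L. Xiao, \textit{Newton slopes for Artin--Schreier--Witt towers}, Math. Ann. 364 (2016).

\bibitem[El]{El} N. Elkies, \textit{Mordell--Weil lattices in characteristic 2, I}, Internat. Math. Res. Notices (1994).

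\bibitem[Et 1]{Et1} J.-Y. Etesse, \textit{Descente étale des $F$-isocristaux surconvergents et rationalité des fonctions $L$ de schémas abéliens}, Ann. Sci. École Norm. Sup. 35 (2002).

\bibitem[Et 2]{Et2} J.-Y. Etesse, \textit{Images directes III: $F$-isocristaux surconvergents}, arXiv preprint (2009).

\bibitem[K-T]{KT} K. Kato, F. Trihan, \textit{On the conjectures of Birch and Swinnerton-Dyer in characteristic $p>0$}, Invent. Math. 153 (2003).

\bibitem[Ka 1]{Ka1} N. Katz, \textit{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. 350 (1973).

\bibitem[Ka 2]{Ka2} N. Katz, \textit{Slope filtration of $F$-crystals}, Astérisque 63 (1979).

\bibitem[Ked 1]{Ked1} K. Kedlaya, \textit{Finiteness of rigid cohomology with coefficients}, Duke Math. J. 134 (2006).

\bibitem[Ked 2]{Ked2} K. Kedlaya, \textit{Slope filtrations for relative Frobenius}, Astérisque 319 (2008).

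\bibitem[Ked 3]{Ked3} K. Kedlaya, \textit{Notes on isocrystals}, J. Number Theory 237 (2022).

\bibitem[K-W]{KW} M. Kosters, D. Wan, \textit{Genus growth in $\Z_p$-towers of function fields}, Proc. Amer. Math. Soc. 146 (2018).

\bibitem[K-Z]{KZ} M. Kosters, H. J. Zhu, \textit{On slopes of $L$-functions of $\Z_p$-covers over the projective line}, J. Number Theory 187 (2018).

\bibitem[KM-U]{KMU} J. Kramer-Miller, J. Upton, \textit{Newton polygons of sums on curves I, II}, arXiv preprints (2021).

\bibitem[Ma]{Ma} B. Mazur, \textit{Rational points of abelian varieties with values in towers of number fields}, Invent. Math. 18 (1972).

\bibitem[Mo]{Mo} P. Monsky, \textit{Formal cohomology III. Fixed point theorems}, Ann. of Math. 93 (1971).

\bibitem[O-T]{OT} T. Ochiai, F. Trihan, \textit{On the Selmer groups of abelian varieties over function fields of characteristic $p>0$}, Math. Proc. Cambridge Philos. Soc. 146 (2009).

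\bibitem[Ta 1]{Ta1} K.-S. Tan, \textit{A generalized Mazur's theorem and its applications}, Trans. Amer. Math. Soc. 362 (2010).

\bibitem[Ta 2]{Ta2} K.-S. Tan, \textit{Selmer groups over $\Z_p^d$-extensions}, Math. Ann. 359 (2014).

\bibitem[T]{T} J. Tate, \textit{Endomorphisms of abelian varieties over finite fields}, Invent. Math. 2 (1966).

\bibitem[T-S]{TS} J. Tate, I. Shafarevich, \textit{The rank of elliptic curves}, Dokl. Akad. Nauk SSSR 175 (1967).

\bibitem[U]{U} D. Ulmer, \textit{$p$-descent in characteristic $p$}, Duke Math. J. 62 (1991).

\bibitem[vdP]{vdP} M. van der Put, \textit{The cohomology of Monsky and Washnitzer}, Mém. Soc. Math. France 23 (1986).

\bibitem[W]{W} D. Wan, \textit{Higher rank case of Dwork's conjecture}, J. Amer. Math. Soc. 13 (2000).

\end{thebibliography}

\end{document}
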